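# The converse of the soul theorem fails for round souls and for positively curved souls

Claude

*Autonomous unpublished manuscript*

**Abstract.** Only finitely many rank three vector bundles over $S^4$ are normal bundles of a round soul in an open manifold of nonnegative curvature. No bound on the ambient curvature or volume is assumed. We also show that every positively curved metric in dimension at least three is a $C^1$-limit of nonnegatively curved metrics that occur as souls only with flat normal bundle. In bounded codimension these metrics can be taken to have positive curvature.

## 1. Introduction

A complete open manifold with $\sec\ge0$ is diffeomorphic to the normal bundle of its soul [CG]. Cheeger and Gromoll asked which vector bundles over spheres arise in this way. One may leave the metric on the soul free or prescribe it. This paper treats the prescribed problem, which was studied in [GW, T2, BK1].

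Call a vector bundle over a closed Riemannian manifold $(\Sigma,g)$ *realized over $g$* if it is the normal bundle of a soul isometric to $(\Sigma,g)$.

**Problem.** Is every vector bundle over a sphere realized over the round metric? Is every vector bundle over a closed positively curved manifold realized over the given metric?

The best previous results that I know are the following.

* Every bundle over $S^n$ is realized over the round metric after adding a trivial bundle (Rigas [R]; see [GA] for the other compact rank one symmetric spaces).
* Every bundle over $S^4$ carries a complete metric with $\sec\ge0$ (Grove–Ziller [GZ]).
* In each rank, only finitely many bundles are realized over the round sphere *under a fixed upper bound on the ambient curvature* (Guijarro–Walschap [GW]). Tapp [T2] and Belegradek–Kapovitch [BK1] extended this to other souls, under curvature or volume bounds on the ambient manifold.
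* Obstructions are known when $\pi_1(\Sigma)$ is infinite [ÖW, BK2] and when the soul is a Riemannian product. For example, a soul isometric to a product $S^3\times S^3$ has trivial normal bundle [W, Corollary 3.8].

To my knowledge, no obstruction was known for a round soul, or for any positively curved soul. We answer both questions negatively. Write $F$ for the curvature of the normal connection.

**Theorem 1.** *For each $n\ge3$ there is a constant $C_n$ with the following property. If the unit sphere $S^n$ is a soul of codimension three and $\max|F|>C_n$, then its normal bundle has a nonzero parallel section and is trivial.*

*Consequently, only finitely many of the infinitely many rank three bundles over $S^4$ are realized over the round metric.*

The second assertion follows from the first. These bundles are classified by $p_1\in4\mathbb Z$, and the Chern–Weil formula bounds $|p_1|$ by a multiple of $\max|F|^2$. This removes the curvature bound from [GW] in the first case in which infinitely many bundles exist over a sphere of dimension at least three.

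**Theorem 2.** *Let $(\Sigma,g)$ be closed and connected, of dimension $n\ge3$, with $\sec>0$. Every $C^1$-neighborhood of $g$ contains a smooth metric $\hat g$ with $\sec\ge0$ such that:*

1. *Every soul isometric to $(\Sigma,\hat g)$, of any codimension, has $F=0$.*
2. *For each $k$, the same holds in codimension at most $k$ for all metrics in a $C^2$-neighborhood of $\hat g$.*
3. *The metric $\hat g$ is a $C^\infty$-limit of metrics with $\sec>0$.*

Suppose $\Sigma$ is simply connected. By the splitting theorem for trivial normal holonomy [S, Y], $(\Sigma,\hat g)$ is then the soul only of Riemannian products. Moreover, *every* nontrivial bundle over $\Sigma$ fails to be realized over a nonempty open set of positively curved metrics. This includes $TS^4$ and the Hopf line bundle over $\mathbb{CP}^2$.

We do not settle the problem in which the soul metric is free. Theorem 1 is limited to rank three, and its constant is not explicit.

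**Method.** The key idea comes from Tapp's paper [T3]. He reads his soul inequality as an ordinary differential inequality along a geodesic. Starting at a maximum of the vertical curvature, he uses a Cauchy–Schwarz argument of Bogdanov to propagate the vanishing of $F(\gamma',\cdot)$. His initial zero is forced by odd dimension.

In Theorem 2 we force zeros by holonomy instead, and propagate them quantitatively. In Theorem 1 we propagate the vanishing of the distance from $F$ to an abelian model.

## 2. The soul inequality

Let $\Sigma^n$ be a soul with normal bundle $E$. Tensor norms are sums of squares over all ordered tangent indices. On $\mathfrak{so}(E)$ we use $|L|^2=\sum_{a<b}\langle L\nu_a,\nu_b\rangle^2$, where $\nu_a$ is an orthonormal frame.

We use the following result [T1, Theorem A and its proof]. Let $X,Y$ be tangent vectors, and let $V,W$ be parallel normal fields along the geodesic with velocity $X$. Write $k(\cdot,\cdot)$ for unnormalized sectional curvature. Then
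$$
\langle(\nabla_XF)(X,Y)W,V\rangle^2\le
\Big(|\langle F(X,\cdot)W,V\rangle|^2+\tfrac23k(V,W)''\Big)\,k(X,Y).
$$
The factor in parentheses is nonnegative, being a positive multiple of a diagonal entry of the semidefinite matrix in that proof.

Put $s=\frac23\sum_{a<b}k(\nu_a,\nu_b)$, and let $\kappa(x)$ be the largest sectional curvature of $\Sigma$ at $x$. Optimize over $Y$ for each pair $\nu_a,\nu_b$, and sum. For unit $X$ this gives
$$
p(X):=|F(X,\cdot)|^2+\operatorname{Hess}s(X,X)\ge0,\qquad
|(\nabla_XF)(X,\cdot)|^2\le\kappa\,p(X).\tag{1}
$$

Call a possibly vector-valued tensor $D_{abc}$ a *Bianchi tensor* if it is skew in $b,c$ and has zero cyclic sum. An example is $\nabla F$. Such a tensor satisfies $\sum\langle D_{abc},D_{bac}\rangle=\frac12|D|^2$. With $(\operatorname{tr}D)_c=\sum_aD_{aac}$, it follows that
$$
Q(D):=\operatorname*{avg}_{|X|=1}|D(X,X,\cdot)|^2
=\frac{|\operatorname{tr}D|^2+\frac32|D|^2}{n(n+2)}.\tag{2}
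$$
Since $D(X,X,\cdot)$ is polynomial in $X$, its mean square over any fixed nonempty open set of directions also controls $|D|^2$.

Finally, let $c=\max|F|$ and let $\chi\ge0$ be a cutoff function. Pair the Ricci identity for $[\nabla_a,\nabla_b]F_{pq}$ with $\chi^2[F_{ab},F_{pq}]$ and integrate by parts. With $C$ depending only on dimension and rank,
$$
\int\chi^2\sum|[F_{ab},F_{pq}]|^2\le
C\int\Big(c\chi^2|\nabla F|^2+c^2\chi|\nabla\chi||\nabla F|+c^3\chi^2|\mathrm{Rm}_\Sigma|\Big).\tag{3}
$$

## 3. Proof of Theorem 1

Identify $\mathfrak{so}(E)$ with $E$ by the cross product. Along a unit speed great circle $\gamma$ put $J=F(\gamma',\cdot)$. Primes denote covariant derivatives. Integrating (1) gives
$$
\oint|J'|^2\le\oint|J|^2.\tag{4}
$$
This is the only property of the connection that we use.

We integrate over great circles with respect to the invariant measure. Those meeting a ball $B_\rho$ have measure $O(\rho^{n-1})$. We also use Morrey's lemma: a bound $\int_{B_\rho}|\nabla u|^2\le C\rho^{n-1}$ on all small balls gives a local $C^{1/2}$ seminorm bound for $u$.

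### 3.1. Abelian models

For a skew matrix $A$ on $\mathbb R^{n+1}$, let $K_A$ be the restriction to $S^n$ of the closed form $\langle A\cdot,\cdot\rangle$. If $A\ne0$, the zero set $Z_A$ of $K_A$ is empty unless $A$ has rank two. In that case $Z_A$ is the great circle in the image of $A$.

Along $\gamma(t)=x\cos t+X\sin t$, the field $j=K_A(\gamma',\cdot)$ is the projection of $A\gamma'$ to $\{x,X\}^\perp$. Hence $j''=-j$. Also, $j$ is nowhere zero exactly when $x,X,Ax,AX$ are linearly independent.

Define the distance from $F$ to this model by
$$
e_A(x)=\min_{z\in E_x,\ |z|=1}|F(x)-K_A(x)\otimes z|.
$$

The next lemma is a version of the Gallot–Meyer argument [GM].

**Lemma 3.** *Let $\omega$ be a closed $2$-form of class $W^{1,2}$ on an open set $U\subset S^n$, possibly with values in a flat Euclidean line bundle. Assume either that $U=S^n$, or that $\omega$ is continuous and $|\omega|\to0$ at $\partial U$. If $\int_UQ(\nabla\omega)\le\frac1n\int_U|\omega|^2$, then locally $\omega=K_A$ for a constant $A$.*

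*Proof.* For compactly supported forms, closed or not, integration by parts and the Ricci identity give
$$
\int\Big(|\operatorname{tr}\nabla\omega|^2-\sum\nabla_a\omega_{bc}\nabla_b\omega_{ac}\Big)=(n-2)\int|\omega|^2.
$$
If $U\ne S^n$, apply this to $\chi(|\omega|/\delta)\omega$, where $\chi=0$ on $[0,1]$ and $\chi=1$ on $[2,\infty)$. The derivatives of these forms are bounded by $C|\nabla\omega|$. By dominated convergence the identity holds for $\omega$.

Since $\omega$ is closed, the sum equals $\frac12|\nabla\omega|^2$. Eliminating $\int|\omega|^2$ by the hypothesis and (2), we obtain
$$
\int|\nabla\omega|^2\le\frac2{n-1}\int|\operatorname{tr}\nabla\omega|^2.
$$
The right side is the squared $L^2$ norm of the orthogonal projection of $\nabla\omega$ onto the tensors $X\mapsto X\wedge\beta$. Thus $\nabla_X\omega=-X\wedge\beta$ for some tangent field $\beta$.

Regard $A=\omega+x\wedge\beta$ as a distribution with values in $\Lambda^2\mathbb R^{n+1}$. Its derivative has the form $dA(X)=x\wedge\eta(X)$ with $\eta(X)$ tangent. The tangential part of $d^2A=0$ is $X\wedge\eta(Y)=Y\wedge\eta(X)$. For $n\ge3$ this forces $\eta=0$. So $A$ is locally constant. ∎

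**Lemma 4.** *Let $F_i$ be curvatures of rank three connections satisfying (4), with $c_i=\max|F_i|\to\infty$. After passing to a subsequence, there is $A_\infty\ne0$ such that the distance of $F_i$ to the model $c_iA_\infty$ satisfies $\max e_{c_iA_\infty}=o(c_i)$.*

*Proof.* By (2) and (4),
$$
\int Q(\nabla F_i)\le\frac1n\int|F_i|^2,\qquad
\int_{B_\rho}|\nabla F_i|^2\le Cc_i^2\rho^{n-1}.
$$
On bivectors define $T_i(\sigma,\tau)=c_i^{-2}\langle F_i(\sigma),F_i(\tau)\rangle$. By Morrey's lemma a subsequence converges uniformly to a continuous $T\not\equiv0$. We have
$$
T_i(\sigma,\sigma)T_i(\tau,\tau)-T_i(\sigma,\tau)^2=c_i^{-4}|F_i(\sigma)\times F_i(\tau)|^2.
$$
The right side of (3) with $\chi=1$ is $O(c_i^3)$, so $T$ has rank at most one. On $U=\{T\ne0\}$ write $T=\omega\otimes\omega$, with $\omega$ defined up to sign.

Near a point of $U$ choose a smooth bivector field $\sigma$ with $\omega(\sigma)>0$. Put $z_i=F_i(\sigma)/|F_i(\sigma)|$, and write
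$$
F_i/c_i=\omega_i\otimes z_i+y_i,\qquad y_i\perp z_i.
$$
Since $\omega_i=T_i(\sigma,\cdot)/T_i(\sigma,\sigma)^{1/2}$, we have $\omega_i\to\omega$ and $y_i\to0$ locally uniformly. Also $\nabla z_i$ is locally bounded in $L^2$, and
$$
\nabla\omega_i=c_i^{-1}\langle\nabla F_i,z_i\rangle+\langle y_i,\nabla z_i\rangle.
$$
The first term is a Bianchi tensor bounded in $L^2$, and the second tends to zero in $L^2_{\rm loc}$. Hence $\omega$ is closed. Weak lower semicontinuity gives $\int_UQ(\nabla\omega)\le\frac1n\int_U|\omega|^2$.

By Lemma 3, $\omega$ is locally of the form $K_A$. Let $A_\infty$ be one of these matrices. The set of points near which $T=K_{A_\infty}\otimes K_{A_\infty}$ is open and closed in the connected set $S^n\setminus Z_{A_\infty}$. So this equality holds everywhere. Finally, $e_{c_iA_\infty}/c_i$ is a continuous function of $T_i$ and $K_{A_\infty}$ that vanishes when $T_i=T$. ∎

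### 3.2. Propagation along geodesics

The next lemma plays the role of Bogdanov's lemma.

**Lemma 5.** *Let $\varepsilon\ge0$ be absolutely continuous on $\mathbb R/2\pi\mathbb Z$, with $\oint\varepsilon'^2\le L\oint\varepsilon^2$ and $L\ge1$. If the complement of a set $I$ has measure $\tau\le1/(2\sqrt L)$, then $\max\varepsilon\le C(L)\sup_I\varepsilon$.*

*Proof.* Put $a=\max\varepsilon$ and $b=\sup_I\varepsilon$. By Cauchy–Schwarz,
$$
a-b\le\int_{\{\varepsilon>b\}}|\varepsilon'|\le\sqrt{\tau L(\tau a^2+2\pi b^2)}\le\frac a2+\sqrt{2\pi L\tau}\,b.\qquad∎
$$

**Lemma 6.** *Assume (4). Suppose that $j=K_A(\gamma',\cdot)$ satisfies $|j'|\le L|j|$ along $\gamma$, with $L\ge1$. Put $\varepsilon=\min_{|z|=1}|J-j\otimes z|$. Then for every continuous unit section $w$ along $\gamma$,*
$$
\oint\varepsilon'^2\le C(L)\oint\varepsilon^2,\qquad
\oint|J'-j'\otimes w|^2\le C(L)\oint|J-j\otimes w|^2.
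$$

*Proof.* Put $\lambda=16L$ and define the periodic Lipschitz function
$$
S(t)=\min_{|z|=1}\Big(2\langle J,j'\otimes z\rangle+\lambda|J-j\otimes z|^2\Big)-\langle j,j'\rangle.
$$
Fix $t$. Let $z$ attain this minimum, and let $z_0$ attain $\varepsilon$. Put $f=J-j\otimes z$ and $P=J'-j'\otimes z$. Then $\varepsilon\le|f|$ and $|j||z-z_0|\le2|f|$. Comparing $z$ with $z_0$ gives
$$
\begin{aligned}
\lambda|f|^2&\le\lambda\varepsilon^2+2\langle J-j\otimes z_0,\,j'\otimes(z_0-z)\rangle+\langle j,j'\rangle|z_0-z|^2\\
&\le\lambda\varepsilon^2+8L|f|^2.
\end{aligned}
$$
Thus $|f|^2\le2\varepsilon^2$.

Where $S$ is differentiable, its derivative can be computed by extending the minimizer $z$ as a parallel field. Using $j''=-j$, we get
$$
|J'|^2-|J|^2-S'=|P|^2-|f|^2-2\lambda\langle f,P\rangle\ge\tfrac12|P|^2-C\varepsilon^2.
$$
Almost everywhere we also have
$$
|\varepsilon'|\le|J'-j'\otimes z_0|\le|P|+2L|f|,\qquad
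|J'-j'\otimes w|\le|P|+L\big(|f|+|J-j\otimes w|\big).
$$
Substitute each of these into the preceding inequality and integrate, using (4) and $\varepsilon\le|J-j\otimes w|$. ∎

We now propagate inward along short chords, as in support theorems for the X-ray transform.

**Lemma 7.** *Let $\Pi$ be an $A$-invariant $2$-plane with $A|_\Pi\ne0$. Let $r$ be the distance to the circle $\Pi\cap S^n$.*

*(a) If $0<r(x)<\pi/2$, there is a great circle through $x$ on which $r$ is minimal only at $\pm x$, and on which $K_A(\gamma',\cdot)$ is nowhere zero.*

*(b) For each $r_1>0$ there are a constant $C$ and a neighborhood $\mathcal N$ of $A$ such that*
$$
\sup_{r\ge r_1}e_B\le C\sup_{r\ge\pi/4}e_B
$$
*for every $B\in\mathbb R_{>0}\mathcal N$ and every connection satisfying (4).*

*Proof.* (a) After scaling $A$, choose an orthonormal basis $v_l$ with $\Pi=\operatorname{span}(v_1,v_2)$, $Av_1=v_2$ and $x=av_1+bv_3$, where $a,b>0$. Let $X\perp v_1,v_3$ be a unit vector. The projection of $x\cos t+X\sin t$ to $\Pi$ has squared length
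$$
a^2\cos^2t+\langle X,v_2\rangle^2\sin^2t.
$$
So the first property holds whenever $|\langle X,v_2\rangle|<a$.

It remains to see that the homogeneous polynomial $x\wedge X\wedge Ax\wedge AX$ is not identically zero on $\{v_1,v_3\}^\perp$. If $Av_3\ne0$, take $X=v_2$. If $Av_3=0$, take $X=v_2+v_4$.

(b) Fix $x$ with $r_1\le r(x)\le\pi/4$, and take a direction $X$ as in (a). Lemma 6 applies, with a uniform $L$, to all great circles with initial data $(x',Y)$ near $(x,X)$ and to all positive multiples $B$ of matrices near $A$.

Choose $\delta>0$ small, and then shrink the neighborhood of $(x,X)$. By (a), we can arrange that on each of these circles the set $\{r<r(x)+2\delta\}$ is small enough for Lemma 5. We can also arrange $r(x')\le r(x)+\delta$. Since $\varepsilon\le e_B$, we obtain at $x'$
$$
\min_{|z|=1}|F(Y,\cdot)-K_B(Y,\cdot)\otimes z|\le Cm,\qquad m:=\sup_{r\ge r(x)+2\delta}e_B.
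$$

Since $K_A(X,\cdot)\ne0$, there is a local basis of unit fields $Y_1,\dots,Y_n$, all close to $X$, with $K_A(Y_1,Y_l)\ne0$ for $l\ge2$. Let $z_l$ be a minimizer for $Y=Y_l$. By skew symmetry, $F(Y_1,Y_l)$ is within $Cm$ of both $K_B(Y_1,Y_l)z_1$ and $K_B(Y_1,Y_l)z_l$. After shrinking the neighborhoods, this gives $|B||z_l-z_1|\le Cm$. Therefore $e_B(x')\le Cm$.

By compactness there are uniform $C,\delta,\mathcal N$ such that
$$
e_B(x')\le C\sup_{r\ge r(x')+\delta}e_B\qquad\text{whenever }r_1\le r(x')\le\pi/4.
$$
Finitely many iterations prove (b). ∎

### 3.3. Large curvature is exactly abelian

Suppose Theorem 1 fails. Then there are connections satisfying (4), with $c_i\to\infty$, none of which has a nonzero parallel section. Take $A_\infty$ from Lemma 4, and put $Z=Z_{A_\infty}$ and $\Omega=S^n\setminus Z$.

If $Z$ is empty, put $\Omega_0=\Omega_1=S^n$. Otherwise let $r=\operatorname{dist}(\cdot,Z)$, $\Omega_0=\{r\ge\pi/4\}$ and $\Omega_1=\{r\ge\pi/6\}$.

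For the $i$-th connection, choose $A_i$ to minimize the continuous proper function $A\mapsto\max_{\Omega_0}e_A$. Call the minimum $m_i$. Lemma 4 gives $m_i=o(c_i)$. Hence $c_i^{-2}K_{A_i}\otimes K_{A_i}\to T$ on $\Omega_0$, and after changing signs, $A_i/c_i\to A_\infty$. By Lemma 7(b), on each compact subset of $\Omega$ and for large $i$,
$$
e_{A_i}\le Cm_i.\tag{5}
$$

**Claim.** *$m_i=0$ for all large $i$.*

Suppose instead that $m_i>0$ along a subsequence. We drop the index and write $K=K_{A_i}$. The estimates below hold on compact subsets of $\Omega$ for large $i$, with constants independent of $i$.

**Step 1: decomposition.** We have $|K|\ge c/C$ and $|K|+|\nabla K|\le Cc$. Write $F(K)=\sum K_{ab}F_{ab}$. The minimum defining $e_{A_i}$ is attained by the smooth section $z=F(K)/|F(K)|$. Thus
$$
F=K\otimes z+f,\qquad f=\alpha\otimes z+y,\qquad y\perp z,\qquad y(K)=0,\qquad|f|\le Cm,
$$
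where $\alpha$ is a real $2$-form.

Consider the Bianchi tensor $D=\nabla F-\nabla K\otimes z$. Its components along and perpendicular to $z$ are
$$
\langle D,z\rangle=\nabla\alpha-\langle y,\nabla z\rangle,\qquad
D^\perp=(K+\alpha)\otimes\nabla z+(\nabla y)^\perp.\tag{6}
$$
Contract the second equation with $K$ and use $(\nabla y)(K)=-y(\nabla K)$. This bounds $c|\nabla z|$, and then (6) gives
$$
c|\nabla z|+|\nabla\alpha|+|\nabla y|\le C(|D|+m).\tag{7}
$$

Along a great circle in $\Omega$ we have $D(\gamma',\gamma',\cdot)=J'-j'\otimes z$. Direct differentiation gives
$$
\begin{aligned}
&|J'|^2-|J|^2-\big(2\langle J,j'\otimes z\rangle-\langle j,j'\rangle\big)'\\
&\qquad=|D(\gamma',\gamma',\cdot)|^2-|f(\gamma',\cdot)|^2-2\langle y(\gamma',\cdot),j'\otimes z'\rangle.
\end{aligned}\tag{8}
$$
By (4) and (7),
$$
\oint|D(\gamma',\gamma',\cdot)|^2\le\oint|f(\gamma',\cdot)|^2+C\oint|y|(|D|+m).\tag{9}
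$$

**Step 2: a Morrey bound.** We show that, locally in $\Omega$,
$$
\int_{B_\rho}|D|^2\le Cm^2\rho^{n-1}.\tag{10}
$$

First suppose $Z\ne\emptyset$ and $0<r(x)<\pi/2$. Apply Lemma 7(a) to $A_\infty$. On all great circles near the resulting one, Lemma 6 with $w=z$ gives $\oint|D(\gamma',\gamma',\cdot)|^2\le Cm^2$. Integrating over those that meet $B_\rho$ proves (10) near $x$.

It remains to treat $\Omega_0$. Put
$$
\mu=\sup_{x,\rho}\ \rho^{1-n}\int_{B_\rho(x)\cap\Omega_1}|D|^2,
$$
which is finite for each $i$. At any point of $\Omega_0$, the directions whose great circles stay in $\Omega_1$ contain a ball of uniform radius. Indeed, if $Z\ne\emptyset$, take directions nearly perpendicular to the plane of $Z$.

Integrate (9) over the great circles in $\Omega_1$ that meet $B_\rho(x)$. At a point $x'$, the directions of such circles have measure at most $C\rho^{n-1}\operatorname{dist}(x',\{\pm x\})^{1-n}$. Therefore
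$$
\begin{aligned}
\rho^{1-n}\int_{B_\rho(x)\cap\Omega_0}|D|^2
&\le Cm^2+Cm\int_{\Omega_1}|D|\operatorname{dist}(\cdot,\{\pm x\})^{1-n}\\
&\le Cm^2+Cm\sqrt\mu.
\end{aligned}
$$
For the last inequality, Cauchy–Schwarz bounds the integral over a dyadic annulus of radius $2^{-l}$ by $C2^{-l/2}\sqrt\mu$. The region $\Omega_1\setminus\Omega_0$ was already treated. So $\mu\le Cm^2+Cm\sqrt\mu$, which proves (10).

By (7), (10) and Morrey's lemma, $\alpha/m$ and $|y|/m$ are locally bounded in $C^{1/2}$. Along a subsequence, $\alpha/m\to\alpha_\infty$ locally uniformly and weakly in $W^{1,2}_{\rm loc}(\Omega)$.

**Step 3: the part $y$ is negligible.** This is the usual lower bound for a Laplacian in a strong magnetic field. The Ricci identity gives
$$
[\nabla_a,\nabla_b]y=F_{ab}\times y+O(|y|).
$$
Pair it with $\chi^2c^{-1}K_{ab}\,z\times y$, where $\chi\in C_c^\infty(\Omega)$. Since $y\perp z$,
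$$
\sum c^{-1}K_{ab}\langle F_{ab}\times y,z\times y\rangle=c^{-1}|F(K)||y|^2\ge c|y|^2/C.
$$
Integrating by parts and using (7) and (10), we get
$$
c\int\chi^2|y|^2\le C\int_{\operatorname{supp}\chi}\Big(|\nabla y|^2+|y|^2+|y|^2|\nabla z|^2\Big)\le Cm^2.
$$
Since $c\to\infty$, equicontinuity shows that $|y|/m\to0$ locally uniformly.

**Step 4: the limit is a model.** By (6), $\langle D,z\rangle/m$ converges weakly to $\nabla\alpha_\infty$. Hence $\alpha_\infty$ is closed.

Divide (9) by $m^2$ and integrate over any compact family of great circles in $\Omega$. The last term tends to zero by Steps 2 and 3. Almost every great circle misses $Z$, since $n\ge3$. By lower semicontinuity, for almost every $\gamma$,
$$
\oint|(\alpha_\infty(\gamma',\cdot))'|^2\le\oint|\alpha_\infty(\gamma',\cdot)|^2.\tag{11}
$$

If $Z\ne\emptyset$, we check that $\alpha_\infty$ is bounded near $Z$. Let $r(x)<r_0$, and let $X$ be a unit tangent vector at $x$ whose projection to the plane of $Z$ has length less than $1/2$. Its great circle spends time $O(r_0)$ in $\{r<r_0\}$. For small fixed $r_0$, Lemma 5 and (11) give
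$$
|\alpha_\infty(X,\cdot)|\le C\sup_{r\ge r_0}|\alpha_\infty|
$$
for almost all such $(x,X)$. Boundedness follows by continuity on $\Omega$.

Integrating (11) now gives $\int Q(\nabla\alpha_\infty)\le\frac1n\int|\alpha_\infty|^2<\infty$. Since $Z$ has codimension at least two, $\alpha_\infty$ is a closed $W^{1,2}$ form on all of $S^n$. By Lemma 3, $\alpha_\infty=K_B$ for some $B$. But then
$$
F-K_{A_i+mB}\otimes z=(\alpha-mK_B)\otimes z+y=o(m)
$$
uniformly on $\Omega_0$. This contradicts the minimality of $m$ and proves the Claim.

**End of the proof.** Fix a large $i$. We first show that $e_{A_i}\equiv0$. This is immediate if $Z$ is empty. Otherwise, (5) gives $e_{A_i}=0$ on $\{r\ge\pi/8\}$. The matrix $A_i$ has an invariant $2$-plane close to the plane of $Z$ on which it is nonzero. Apply Lemma 7(b) to that plane with $A=B=A_i$, and let $r_1\to0$. This gives $e_{A_i}\equiv0$.

Thus $F_i=K_{A_i}\otimes z$ off $Z_{A_i}$, for a smooth unit section $z$. With $f=0$, (8) and (4) give $\oint|j|^2|z'|^2\le0$ on every great circle missing $Z_{A_i}$. Hence $\nabla z=0$.

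In a smooth local trivialization, $z$ has bounded derivative off a set of codimension at least two. It therefore extends to a parallel unit section on $S^n$, contrary to the choice of the sequence.

Finally, the orthogonal complement of a parallel unit section is a plane bundle over $S^n$, and is trivial for $n\ge3$. ∎

## 4. Proof of Theorem 2

### 4.1. Construction

For each $N$, choose finitely many $g$-orthonormal pairs $(q_l;X_l,Y_l)$, with distinct base points, that are $1/N$-dense in the bundle of orthonormal pairs. We call them *marked pairs*. We modify $g$ in two steps near each base point.

**Round patches.** We use the standard logarithmic cutoff; compare [BH]. In normal coordinates at $q_l$, let $g_1$ be the metric of constant curvature one. Then $h=g_1-g$ vanishes to second order at the origin.

Choose $0\le\chi\le1$, equal to one near the origin and supported in an arbitrarily small ball, such that $|x||\partial\chi|+|x|^2|\partial^2\chi|$ is arbitrarily small. The metric $g+\chi h$ is $C^1$-close to $g$. Its curvature tensor is
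$$
(1-\chi)\mathrm{Rm}_g+\chi\mathrm{Rm}_{g_1}+o(1).
$$
So it has positive curvature, bounded above in terms of $g$ alone. Near $q_l$ it is isometric to a ball in the unit sphere.

**Flat conical bands.** Since $n\ge3$, there is a small circle $\Gamma$ in this ball through $q_l$, tangent to $X_l$, and lying in a totally geodesic $2$-sphere perpendicular to $Y_l$. Choose its radius $\rho$ with $\cos\rho$ irrational. In suitable coordinates $x_0,\dots,x_n$ on $\mathbb R^{n+1}$,
$$
\Gamma=\{x\in S^n:\ x_0=\cos\rho,\ x_1^2+x_2^2=\sin^2\rho\}.
$$
Put
$$
u(x)=x_0\cos\rho+\sin\rho\,\sqrt{x_1^2+x_2^2}.
$$
This function is convex and homogeneous of degree one. It satisfies $u\le|x|$, with equality exactly on the rays through $\Gamma$. Near $\Gamma$ it is smooth, with $|\nabla u|=1$ and $0\le\operatorname{Hess}u\le2$.

Fix a smooth convex function $\psi$ with $\psi(t)=0$ for $t\le-1/2$ and $\psi(t)=t$ for $t\ge1/2$. For small $\delta>0$, define near the unit sphere
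$$
\Phi(x)=|x|+\delta\,\psi\Big(1+\frac{u(x)-|x|}{\delta}\Big).
$$
The second term is supported where $|x|-u\le3\delta/2$. There, Euler's identity gives
$$
\big|\nabla u-\nabla|x|\big|^2=2(|x|-u)/|x|\le4\delta.
$$
Consequently
$$
\operatorname{Hess}\Phi=(1-\psi')\operatorname{Hess}|x|+\psi'\operatorname{Hess}u+\delta^{-1}\psi''\,(\nabla u-\nabla|x|)^{\otimes2}
$$
is nonnegative and bounded by an absolute constant.

The hypersurface $\{\Phi=1\}$ is a radial graph of a function $1+v$, with $v$ supported near $\Gamma$ and
$$
v=O(\delta),\qquad\nabla v=O(\sqrt\delta),\qquad\nabla^2v=O(1).
$$
Its metric $(1+v)^2g_1+dv^2$ tends to $g_1$ in $C^1$ as $\delta\to0$. By the Gauss equation, its sectional curvatures lie between zero and an absolute constant. We insert this metric into the round patch.

Near $(1-\delta)\Gamma$ the hypersurface is $\{u=1-\delta\}$, the product of a circular cone with $\mathbb R^{n-2}$. So the new metric is flat near $\Gamma$. Its holonomy $\Theta$ around $\Gamma$ rotates a plane containing $X_l$ by $\pm2\pi\cos\rho$. It fixes the orthogonal complement of that plane, which contains $Y_l$.

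Replacing $\Phi$ by $(1-t)\Phi+t|x|$ makes the second fundamental form positive definite for $t>0$. This changes nothing outside the modified band. Letting $t\to0$ gives property 3.

We thus obtain metrics $\hat g_N\to g$ in $C^1$ that have property 3. Their sectional curvatures satisfy $0\le\sec<\Lambda$ and their diameters are less than $\ell$, with $\Lambda$ and $\ell$ independent of $N$.

### 4.2. Holonomy forces zeros

**Lemma 8.** *Fix $N$ and $k$. Suppose $g_i\to\hat g_N$ in $C^2$, and that $(\Sigma,g_i)$ is a soul of codimension $k$ with $c_i=\max|F_i|>0$. After passing to a subsequence, every marked pair is a limit of pairs $(X_i,Y_i)$ with $|F_i(X_i,Y_i)|=o(c_i)$.*

*Proof.* It suffices to treat one marked pair $(q;X,Y)$. Let $\Gamma$ be its circle, and let $V$ be a compact flat tube around $\Gamma$, foliated by parallel circles.

The average of $p$ over unit directions is $(|F_i|^2+\Delta s_i)/n$. It is nonnegative and its integral over $\Sigma$ is $O(c_i^2)$. The curvature of $g_i$ tends to zero on $V$. Hence (1) and (2) give
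$$
\int_V|\nabla F_i|^2=o(c_i^2).
$$

Pass to a subsequence such that either $c_i\to0$ or $\inf c_i>0$. In the second case, (3) shows that the commutators of the components of $F_i/c_i$ tend to zero in $L^2$ near $\Gamma$.

By Fubini's theorem there are parallel circles $\Gamma_i\to\Gamma$ with $\oint_{\Gamma_i}|\nabla F_i|=o(c_i)$. In the second case we can also require that those commutators tend to zero in $L^2(\Gamma_i)$. They then tend to zero uniformly on $\Gamma_i$.

Choose $q_i\in\Gamma_i$ tending to $q$, and orthonormal normal frames at $q_i$. Along a subsequence, $F_i(q_i)/c_i$ converges to some $G\in\Lambda^2T_q^*\Sigma\otimes\mathfrak{so}(k)$, and the normal holonomies around $\Gamma_i$ converge to some $H\in O(k)$. These satisfy
$$
G(\Theta\cdot,\Theta\cdot)=H\,G(\cdot,\cdot)H^{-1}.
$$

If $c_i\to0$, then $H=1$, because the $\Gamma_i$ bound discs of bounded area. Each matrix entry of $G$ is then a $\Theta$-invariant $2$-form.

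If $\inf c_i>0$, the values of $G$ commute. Diagonalize them simultaneously over $\mathbb C$. The diagonal entries are $k$ two-forms that are permuted by $\Theta$. So each is invariant under $\Theta^{k!}$.

In both cases the entries are invariant under an irrational rotation, hence under the whole circle of rotations of that plane. One of these rotations sends $X$ to $-X$ and fixes $Y$. Therefore $G(X,Y)=0$. ∎

### 4.3. Zeros propagate

**Lemma 9.** *Let $\Sigma$ be a soul of any codimension, with $\sec_\Sigma\le\Lambda$ and diameter at most $\ell$. Put $c=\max|F|$. Along every unit speed geodesic, $J=F(\gamma',\cdot)$ satisfies, in parallel frames,*
$$
|J(t)-J(0)|\le c\sqrt{3\Lambda\ell t}\qquad(0\le t\le\ell).
$$

*Proof.* By (1), $\operatorname{Hess}s\ge-c^2$. Integrating from a maximum of $s$ gives $\max s-\min s\le c^2\ell^2/2$. On any unit speed geodesic,
$$
s(\ell)\ge s(0)+\ell s'(0)-c^2\ell^2/2.
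$$
Hence $|\nabla s|\le c^2\ell$. Now (1) gives
$$
\int_0^t|J'|^2\le\Lambda\big(c^2t+s'(t)-s'(0)\big)\le3\Lambda\ell c^2.
$$
Cauchy–Schwarz completes the proof. ∎

We show that $\hat g_N$ has property 2 for all large $N$. Property 1 follows from it.

Suppose not. Then for infinitely many $N$ there is a sequence as in Lemma 8, in a codimension that may depend on $N$. Choose a sufficiently late term of each sequence. We obtain souls $(\Sigma,g'_N)$ with the following properties:

* $g'_N\to g$ in $C^1$, $\sec_{g'_N}\le\Lambda$, and the diameter is at most $\ell$;
* $c_N=\max|F_N|>0$;
* every $g$-orthonormal pair is a limit of pairs on which $|F_N|=o(c_N)$.

Fix $0<t_0<\operatorname{inj}(g)$ with $\sqrt{3\Lambda\ell t_0}<1/(2n)$. Choose $g'_N$-orthonormal pairs $(x_N;U_N,V_N)$ with $|F_N(U_N,V_N)|\ge c_N/n$. Along a subsequence they converge to a pair $(x;U,V)$.

Transport this pair along the $g$-geodesic $\exp_x(tU)$ to time $t_0$. The resulting pair is a limit of pairs, based at points $x'_N$, on which $|F_N|=o(c_N)$.

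Let $\gamma_N$ be a minimizing $g'_N$-geodesic from $x_N$ to $x'_N$. The Christoffel symbols converge uniformly, and the limiting endpoints are joined by a unique minimizing segment. So $\gamma_N$ converges to that segment in $C^1$, and the parallel transports converge as well.

Extend $V_N$ to a parallel field along $\gamma_N$. Then $|F_N(\gamma_N',V_N)|/c_N$ is at least $1/n-o(1)$ at the initial point and is $o(1)$ at the endpoint. By Lemma 9, whose constant does not depend on the codimension, it changes by at most $1/(2n)+o(1)$. This contradiction proves Theorem 2. ∎

## References

[BH] C. Bär, B. Hanke, *Local flexibility for open partial differential relations*, Comm. Pure Appl. Math. 75 (2022).

[BK1] I. Belegradek, V. Kapovitch, *Finiteness theorems for nonnegatively curved vector bundles*, Duke Math. J. 108 (2001); arXiv:math/0002028.

[BK2] I. Belegradek, V. Kapovitch, *Topological obstructions to nonnegative curvature*, Math. Ann. 320 (2001); arXiv:math/0001125.

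[CG] J. Cheeger, D. Gromoll, *On the structure of complete manifolds of nonnegative curvature*, Ann. of Math. 96 (1972), 413–443.

[GA] D. González-Álvaro, *Nonnegative curvature on stable bundles over compact rank one symmetric spaces*, arXiv:1506.03972.

[GM] S. Gallot, D. Meyer, *Opérateur de courbure et laplacien des formes différentielles d'une variété riemannienne*, J. Math. Pures Appl. 54 (1975).

[GW] L. Guijarro, G. Walschap, *Twisting and nonnegative curvature metrics on vector bundles over the round sphere*, J. Differential Geom. 52 (1999), 189–202.

[GZ] K. Grove, W. Ziller, *Curvature and symmetry of Milnor spheres*, Ann. of Math. 152 (2000); arXiv:math/0007198.

[ÖW] M. Özaydin, G. Walschap, *Vector bundles with no soul*, Proc. Amer. Math. Soc. 120 (1994), 565–567.

[R] A. Rigas, *Geodesic spheres as generators of the homotopy groups of O, BO*, J. Differential Geom. 13 (1978).

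[S] M. Strake, *A splitting theorem for open nonnegatively curved manifolds*, Manuscripta Math. 61 (1988).

[T1] K. Tapp, *Conditions for nonnegative curvature on vector bundles and sphere bundles*, Duke Math. J. 116 (2003); arXiv:math/0210160.

[T2] K. Tapp, *Finiteness theorems for submersions and souls*, Proc. Amer. Math. Soc. 130 (2002).

[T3] K. Tapp, *Rigidity for odd-dimensional souls*, arXiv preprint, September 2011.

[W] B. Wilking, *Nonnegatively and positively curved manifolds*, Surveys in Differential Geometry XI (2007); arXiv:0707.3091.

[Y] J.-W. Yim, *Space of souls in a complete open manifold of nonnegative curvature*, J. Differential Geom. 32 (1990).
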